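\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{On the holomorphic sectional curvature of twistor spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the twistor space of every compact anti-self-dual four-manifold carries a Hermitian metric of positive holomorphic sectional curvature, whatever the curvature of the base. As a consequence, every finitely presented group is the fundamental group of a compact Hermitian threefold of positive holomorphic sectional curvature, and three is the smallest dimension with this property. In the K\"ahler case only the trivial group occurs. We also give an elementary non-K\"ahler example in dimension two.
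\end{abstract}

\maketitle

\section*{Introduction}
Positive holomorphic sectional curvature is a strong condition on a K\"ahler metric. Tsukamoto \cite{Ts} proved in 1957 that a complete K\"ahler manifold with $H\ge\mathrm{const}>0$ is compact and simply connected. Yau \cite{Yau} asked for an algebro-geometric description of these manifolds. After work of Heier and Wong \cite{HW}, Yang \cite{Y2} showed that they are projective and rationally connected.

For a Hermitian metric one defines $H$ by means of the Chern connection. A compact manifold with $H>0$ still has Kodaira dimension $-\infty$, see \cite{Y1}. The problem considered here is what the condition $H>0$ says about the fundamental group once the K\"ahler hypothesis is dropped. Hermitian versions of the K\"ahler theorems are discussed by Yang and Zheng \cite{YZ} in terms of their slightly stronger notion of real bisectional curvature.

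The standard source of examples is Hitchin's method of shrinking the fibers of a holomorphic fibration \cite{H1}, see also \cite{AHZ}. Its Hermitian form, due to Chaturvedi and Heier \cite{CH}, requires $H>0$ on the fibers and on the base. The Chern curvature of the usual metrics on a twistor space was computed by Davidov, Grantcharov and Mu\v{s}karov \cite{DGM}. For these metrics, too, positivity in horizontal directions depends on positivity of the base. Our main result needs no such assumption.\\

\noindent
{\bf Theorem A.}
The twistor space of every compact anti-self-dual four-manifold admits a Hermitian metric of positive holomorphic sectional curvature.\\

This includes flat tori, K3 surfaces and the negatively curved quaternionic K\"ahler four-manifolds. Together with the existence theorem of Taubes \cite{Ta} it solves the above problem: there is no restriction at all.\\

\noindent
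{\bf Theorem B.}
Let $n\ge3$. Every finitely presented group is the fundamental group of a compact Hermitian manifold of complex dimension $n$ with positive holomorphic sectional curvature. This is false for $n\le 2$.\\

We also obtain simply connected examples with arbitrarily large $\chi(\mathcal O)$, and complete non-compact ones with $H\ge1$ (Corollary \ref{cor_further}). Whether a compact manifold of K\"ahler type with a Hermitian metric of positive $H$ is rationally connected is not decided here.

The starting point is Sch\"afer's treatment of twistor spaces over negatively curved bases \cite{S}. There the geometry is controlled by the canonical variation of the twistor fibration, and by the quaternionic structure which the vertical vectors induce on the horizontal bundle. We use both ingredients. The canonical variation, with small fibers, makes the curvature of the base negligible. It leaves a model with $H\ge0$ in which $H$ vanishes on all horizontal directions. The quaternionic structure turns an anisotropy of the horizontal metric into positive curvature, so that only two null directions remain at each point. These are removed by a rapidly oscillating perturbation whose effect is of second order. The use of oscillations goes back to Nash \cite{N}, and the study of higher variations of curvature along the null directions to Bourguignon, Deschamps and Sentenac \cite{BDS}. Twistor spaces were used to realize arbitrary fundamental groups in complex geometry in \cite{Ta} and in symplectic geometry in \cite{FP}.

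In the first section we recall a variational formula for $H$ and treat small dimensions. The second section contains the flat model and the limit of small fibers. In the third section we reduce the problem to two null directions. The perturbation is constructed in section four, and the theorems are proved in the last section.

\section{Holomorphic sectional curvature}
\subsection{A variational formula}
Let $(X,J)$ be a complex manifold. We identify $(TX,J)$ with $T^{1,0}X$ and regard a Hermitian form $h$, definite or not, as the real function $h(v)=h_{k\bar l}v^k\bar v^l$. For a Hermitian metric $g$ with Chern connection $\nabla$ and curvature $R$ we put
$$R_g(v)=R(v,\bar v,v,\bar v),\qquad H(v)=R_g(v)/g(v)^2 .$$
For a holomorphic germ $\gamma:(\bC,0)\to X$ and a Hermitian form $h$ let
$$L_\gamma h=-\partial_t\partial_{\bar t}\,h(\gamma'(t))\big|_{t=0}.$$
This is linear in $h$ and depends only on the $2$-jet of $\gamma$. The next lemma is a form of an observation of Wu \cite{W}.

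\begin{lemma}\label{lem_wu}
One has $R_g(v)=\max\{L_\gamma g\,:\,\gamma'(0)=v\}$. If $\gamma$ attains the maximum and $g+h$ is positive definite, then
\begin{equation}\label{eq_convex}
R_{g+h}(v)\ge R_g(v)+L_\gamma h,\qquad L_\gamma h=\frac{d}{d\tau}\Big|_{\tau=0}R_{g+\tau h}(v).
\end{equation}
\end{lemma}
\begin{proof}
Since $\gamma'$ is a holomorphic section of $\gamma^*TX$, we have $L_\gamma g=R_g(v)-g(\nabla_v\gamma')$. The vector $\nabla_v\gamma'$ can be prescribed by the choice of $\gamma''(0)$. This gives the first claim and hence the inequality. The smooth function $\tau\mapsto R_{g+\tau h}(v)-R_g(v)-\tau L_\gamma h$ is therefore non-negative near $0$. It vanishes at $0$, and so does its derivative.
\end{proof}

\subsection{Small dimensions}
\begin{Prop}\label{prop_small}
A compact Hermitian manifold with $H>0$ has no non-zero holomorphic one-form. If its complex dimension is at most two, then $b_1\le1$.
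\end{Prop}
\begin{proof}
Let $\alpha\ne0$ be a holomorphic one-form and let $v$ maximize $|\alpha(v)|^2/g(v)$. Choose $\gamma$ with $\gamma'(0)=v$ and $L_\gamma g>0$. The function $\log|\alpha(\gamma')|^2$ is harmonic, while $\partial_t\partial_{\bar t}\log g(\gamma')<0$ at $t=0$. This contradicts maximality. On a curve or a surface one has $b_1\le 2h^{1,0}+1$, see \cite[Chapter IV]{BHPV}.
\end{proof}

The value $b_1=1$ does occur. The following elementary example is not needed later, but it shows the second order effect in its simplest form.

\begin{Prop}\label{prop_hopf}
On the Hopf surface $(\bC^2\setminus\{0\})/(z\sim2z)$ consider the forms
$$\alpha_1=|z|^{-2}(\bar z_1dz_1+\bar z_2dz_2),\qquad \alpha_2=|z|^{-2}(z_1dz_2-z_2dz_1).$$
For small real $\tau\neq0$ the metric $g_\tau=|\alpha_1|^2+|\alpha_2|^2+2\tau\re(\bar\alpha_1\alpha_2)$ has $H>0$. It even has positive real bisectional curvature, that is, $\sum R_{k\bar kl\bar l}\,a_ka_l>0$ in every unitary frame for all $a_1,a_2\ge0$ which are not both zero.
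\end{Prop}
\begin{proof}
Both forms are invariant under the transitive group $SU(2)\times\bR_+$, so we work at $z=(1,0)$. The metric $g_0=|dz|^2/|z|^2$ satisfies $R(v,\bar v,w,\bar w)=|\alpha_2(v)|^2g_0(w)$. Thus $H>0$ has to be checked only for $v=(1,u)$ with $u$ small. With $\zeta=z_2/z_1$ we have
$$\alpha_1=\frac{dz_1}{z_1}+\frac{\bar\zeta\,d\zeta}{1+|\zeta|^2},\qquad \alpha_2=\frac{z_1}{\bar z_1}\,\frac{d\zeta}{1+|\zeta|^2}.$$
For the germ $z_1=e^t$, $\zeta=ut+qt^2/2$ this gives
$$L_\gamma g_\tau=-|q|^2-2\re(q\bar u)+2\tau\re(u+q)$$
up to terms of order three in $(u,q,\tau)$. For $q=\tau-u$ the right-hand side is $|u|^2+\tau^2$, and Lemma \ref{lem_wu} yields $H>0$. Finally, $R_{1\bar12\bar2}+R_{2\bar21\bar1}$ equals $1$ in every unitary frame of $g_0$, so it stays positive for small $\tau$.
\end{proof}

\section{Twistor spaces and the canonical variation}
Let $(M,g_M)$ be a compact connected oriented anti-self-dual four-manifold. Its twistor space $\pi:Z\to M$ is the bundle of orthogonal complex structures which are compatible with the orientation. The Levi-Civita connection gives a splitting
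$$TZ=\cH\oplus\cV,\qquad v=x+u,$$
which is invariant under the complex structure $J$ of Atiyah, Hitchin and Singer \cite{AHS}. We have two semi-definite Hermitian forms. The first is $b=\pi^*g_M$, with kernel $\cV$. The second, denoted by $k$, has kernel $\cH$ and is the round metric $|d\zeta|^2/(1+|\zeta|^2)^2$ on the fibers. Up to scale, the canonical variation is the family $\delta^{-2}b+k$.

\subsection{The flat model}\label{sect_flat}
Let $y_1,y_2$ be unitary coordinates on $\bR^4=\bC^2$. The twistor space $\bR^4\times S^2$ has holomorphic coordinates
$$w_1=y_1+\zeta\bar y_2,\qquad w_2=y_2-\zeta\bar y_1,\qquad\zeta,$$
where $\zeta=0$ is the standard complex structure of $\bC^2$. We use the $(1,0)$-forms
$$\sigma_1=dy_1+\zeta\,d\bar y_2=dw_1-\bar y_2\,d\zeta,\qquad \sigma_2=dy_2-\zeta\,d\bar y_1=dw_2+\bar y_1\,d\zeta,\qquad\sigma_3=d\zeta .$$
Then $b=b_1+b_2$ with $b_a=|\sigma_a|^2/(1+|\zeta|^2)$.

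The complex structure $I(y_1,y_2)=(iy_1,-iy_2)$ induces the opposite orientation. On $\cH$ it satisfies $\sigma_1\circ I=i\sigma_1$ and $\sigma_2\circ I=-i\sigma_2$. Hence
\begin{equation}\label{eq_split}
\cH=E_1\oplus E_2,\qquad E_1=\ker(J-I),\quad E_2=\ker(J+I),
\end{equation}
and $b_a$ is the component of $b$ on $E_a$. In other words, $I$ arises from $J|_{\cH}$ by reversing the sign on $E_2$.

Every $2$-jet of a holomorphic curve through the origin is represented by
\begin{equation}\label{eq_germ}
\gamma:\qquad w_a=x_at+\tfrac12p_at^2,\qquad \zeta=ut+\tfrac12qt^2 .
\end{equation}
Up to terms of order three in $t$ we have $y_1=x_1t+\frac12p_1t^2-u\bar x_2t\bar t$ and $y_2=x_2t+\frac12p_2t^2+u\bar x_1t\bar t$. Therefore, modulo $t^2$, $\bar t^2$ and terms of order three,
\begin{equation}\label{eq_sigma}
\begin{aligned}
\sigma_1(\gamma')&=x_1+p_1t-u\bar x_2\,\bar t-(|u|^2x_1+q\bar x_2)\,t\bar t,\\
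\sigma_2(\gamma')&=x_2+p_2t+u\bar x_1\,\bar t-(|u|^2x_2-q\bar x_1)\,t\bar t,\\
\sigma_3(\gamma')&=u+qt .
\end{aligned}
\end{equation}

\begin{Prop}\label{prop_flat}
Let $0\le c\le1$ and $g=\lambda_1b_1+\lambda_2b_2+k$, where $\lambda_1=1+c$ and $\lambda_2=1$. Put $\nu_1=2+3c$ and $\nu_2=2-c$. For $v=(x_1,x_2,u)$ at the origin one has
\begin{equation}\label{eq_Rflat}
R_g(v)=c^2|x_1x_2|^2+|u|^2\left(\nu_1|x_1|^2+\nu_2|x_2|^2+2|u|^2\right).
\end{equation}
For $v\in E_a$ the maximum in Lemma \ref{lem_wu} is attained by the straight line $y=tv$, $\zeta=0$.
\end{Prop}
\begin{proof}
We collect the coefficient of $t\bar t$ in $g(\gamma')$. Using \eqref{eq_sigma} and $(1+|\zeta|^2)^{-1}=1-|u|^2t\bar t+\dots$ we find
\begin{equation}\label{eq_Lflat}
\begin{aligned}
L_\gamma g={}&-\lambda_1|p_1|^2-\lambda_2|p_2|^2-|q|^2+2(\lambda_1-\lambda_2)\re(q\bar x_1\bar x_2)\\
&+|u|^2\left((3\lambda_1-\lambda_2)|x_1|^2+(3\lambda_2-\lambda_1)|x_2|^2+2|u|^2\right).
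\end{aligned}
\end{equation}
The maximum is attained at $p_1=p_2=0$, $q=cx_1x_2$.
\end{proof}

\begin{remark}
The map $j(x_1,x_2)=(-\bar x_2,\bar x_1)$, which multiplies $u$ and $q$ in \eqref{eq_sigma}, is the quaternionic structure induced on $\cH$ by a vertical vector, as in \cite{S}. The first term of \eqref{eq_Rflat} is $|g(x,jx)|^2$. For $c=0$ all horizontal directions are null. For $c>0$ only $E_1$ and $E_2$ are.
\end{remark}

\subsection{Small fibers and fast phases}
Fix a smooth map $\psi=(\psi_1,\dots,\psi_N):M\to\bR^N$ and let $T^N=\bR^N/2\pi\bZ^N$. For $\delta\in\bR$ put $S_\delta(x+u)=\delta x+u$.

\begin{definition}
A \textsf{profile} is a smooth family $g(z,\theta)$ of Hermitian forms on $T_zZ$, where $z\in Z$ and $\theta\in T^N$. For $\delta\ne0$ and $\theta_0\in T^N$ its \textsf{realization} is the Hermitian form
$$g^{\delta,\theta_0}_z=g\bigl(z,\theta_0+\delta^{-1}\psi(\pi z)\bigr)\circ S_\delta^{-1}$$
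on $Z$. For $m\in M$ and $\theta\in T^N$ the \textsf{frozen form} is the Hermitian form on the flat twistor space $T_mM\times Z_m$ whose value at $(y,z)$ is $g(z,\theta+d\psi_m(y))$. Here the tangent space at $(y,z)$ is identified with $\cH_z\oplus\cV_z$.
\end{definition}

The realization of $b+k$ is the canonical variation. For a positive definite profile $g$, $\delta\ne0$ and $v\in T_zZ$ we set
$$\Phi_g(z,\theta,\delta,v)=R_{g^{\delta,\theta_0}}(S_\delta v),\qquad\text{where }\theta_0=\theta-\delta^{-1}\psi(\pi z).$$
Note that $\Phi_g(z,\theta,\delta,\lambda v)=|\lambda|^4\Phi_g(z,\theta,\delta,v)$ for $\lambda\in\bC$.

A local oriented orthonormal frame of $M$ trivializes $Z$. Let $X_1,\dots,X_4$ be the horizontal lifts of this frame, and let $U_1,U_2$ be a local frame of the factor $S^2$.

\begin{lemma}\label{lem_limit}
Let $g$ be a positive definite profile.
\begin{itemize}
\item[(i)] $\Phi_g$ extends smoothly to $\delta=0$. More precisely, it is locally a smooth function, independent of $g$, of $z,\delta,v$, of the coefficients of $g$ in the frame $(X_\mu,U_l)$, and of their derivatives of order at most two with respect to
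$$D_\mu=\delta X_\mu+\sum_j X_\mu(\psi_j\circ\pi)\,\partial_{\theta_j}\qquad\text{and}\qquad U_l .$$
\item[(ii)] $\Phi_g(z,\theta,0,v)$ is the curvature $R(v)$ of the frozen form at the point $(0,z)$.
\item[(iii)] If $g$ does not depend on $\theta$ and makes $\cH$ and $\cV$ orthogonal, then $\Phi_g$ is invariant under the involution $\iota:(\delta,x+u)\mapsto(-\delta,x-u)$.
\end{itemize}
\end{lemma}
\begin{proof}
In any frame the Chern curvature is a universal smooth expression in the matrices of $J$ and of the metric, the structure functions of the frame, and the derivatives of these along the frame. The metric is differentiated at most twice.

We apply this to the frame $(\delta X_\mu,U_l)$. The matrix of $J$ depends only on the point of $S^2$. The brackets $[X_\mu,U_l]$ and $[U_1,U_2]$ are vertical, and
$$[\delta X_\mu,\delta X_{\mu'}]=\delta\,\bigl(\delta[X_\mu,X_{\mu'}]^{\cH}\bigr)+\delta^2[X_\mu,X_{\mu'}]^{\cV}.$$
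So the structure functions are polynomials in $\delta$. At $\delta=0$ they are those of the corresponding product frame of $T_mM\times Z_m$.

The matrix of the realization in our frame is that of $g$ in the frame $(X_\mu,U_l)$, evaluated at $\theta=\theta_0+\psi\circ\pi/\delta$. On such functions $\delta X_\mu$ acts as $D_\mu$, and $U_l$ acts only on the variable $z$. At $\delta=0$ these operators and their products give the derivatives of the frozen form along the product frame. This proves (i) and (ii).

In the situation of (iii) the realizations for $\delta$ and $-\delta$ coincide, and $S_{-\delta}(x-u)=-S_\delta(x+u)$.
\end{proof}

We shall use the following consequence of Taylor's formula. Let $|v|^2=(b+k)(v)$.
\begin{equation}\label{eq_even}
\parbox{0.84\textwidth}{A smooth $\iota$-invariant function on $\{|\delta|\le1,\ |v|=1\}$ which vanishes for $(\delta,u)=(0,0)$ is $O(|u|^2+\delta^2)$.}
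\end{equation}

\section{Reduction to two null directions}
We want to transplant the splitting \eqref{eq_split} to $Z$. In general this is possible only away from one fiber, so we first make the curvature positive near that fiber. Fix a point $o\in M$.

\begin{lemma}\label{lem_bump}
There are a positive function $F$ on $M$, an open ball $B$ around $o$ and $\eta>0$ such that the profile $g_0=Fb+k$ satisfies
\begin{equation}\label{eq_bump}
\Phi_{g_0}\ge\eta\left(|u|^2|v|^2+\delta^2|v|^4\right)\qquad\text{over }\overline B,\text{ for }|\delta|\le1 .
\end{equation}
\end{lemma}
\begin{proof}
Let $|v|=1$. By Lemma \ref{lem_limit} and \eqref{eq_Rflat} with $c=0$, we can write $\Phi_{b+k}=2|u|^2+\delta\varphi$, where $\varphi$ is smooth and odd under $\iota$. Thus $\varphi=O(|u|+|\delta|)$, and
$$\Phi_{b+k}\ge|u|^2-C\delta^2$$
for some constant $C$.

Choose $F>0$ with $F(o)=1$, $dF_o=0$ and $\mathrm{Hess}_oF=-2\Lambda g_M$. For every germ $\gamma$ with $\pi\gamma(0)=o$ and $\gamma'(0)=S_\delta v$ one has $L_\gamma(\delta^{-2}(F-1)b)=\Lambda\delta^2|x|^4$. By \eqref{eq_convex} we obtain over $o$
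$$\Phi_{g_0}\ge|u|^2-C\delta^2+\Lambda\delta^2|x|^4 .$$
For $|\delta|\le\delta_1$ with $\delta_1$ small, and for $\Lambda$ large, the right-hand side is at least $\frac14(|u|^2+\delta^2)$.

To cover $\delta_1\le|\delta|\le1$, note that $\Phi_{b+k}\ge2$ on vertical unit vectors, by Lemma \ref{lem_wu} applied to germs in a fiber. So $\Phi_{b+k}\ge1$ when $|x|$ is smaller than some fixed positive number. For the remaining $v$ the term $\Lambda\delta^2|x|^4$ dominates once $\Lambda$ is large enough. Hence $\Phi_{g_0}\ge\frac14(|u|^2+\delta^2)$ over $o$ for all $|\delta|\le1$.

Over every $m\in M$ the function $\Phi_{g_0}$ is $\iota$-invariant. It vanishes for $(\delta,u)=(0,0)$, because the frozen form is the flat model with $c=0$ for the scalar product $F(m)g_M$. In a local trivialization its derivatives with respect to $m$ have the same two properties. By \eqref{eq_even} its values over $m$ and over $o$ differ by $O(d(m,o)(|u|^2+\delta^2))$. This gives \eqref{eq_bump} on a small ball.
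\end{proof}

From now on we write $b$ for $Fb$ and $g_M$ for $Fg_M$, but we keep the splitting $\cH\oplus\cV$. Then $g_0=b+k$, and \eqref{eq_bump} holds for the new norm after decreasing $\eta$.

On $M\setminus\{o\}$ there is an orthogonal almost complex structure $I$ which induces the opposite orientation. Indeed, $M$ is $\mathrm{spin}^c$. The negative spinor bundle has real rank four, so it has a nowhere vanishing section over the open manifold $M\setminus\{o\}$, and such a section defines $I$. Since $I$ commutes with all elements of $Z$, formula \eqref{eq_split} defines complex line bundles $E_1,E_2$ and forms $b_1,b_2$ over $M\setminus\{o\}$.

Let $z\in Z_m$ with $m\ne o$. Unit vectors in $E_1$ and $E_2$ at $z$ define coordinates $y_1,y_2$ on $T_mM$. They identify $T_mM\times Z_m$, with its splitting, with the model of section \ref{sect_flat}, and $(0,z)$ with the origin. We call these coordinates \textsf{adapted} to $z$.

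Fix a ball $B_1$ around $o$ with $\overline{B_1}\subset B$, and put $W=\pi^{-1}(M\setminus B_1)$.

\begin{Prop}\label{prop_back}
There are $c\in(0,1]$ and a positive definite profile $g_1$, independent of $\theta$, such that
\begin{itemize}
\item[(i)] $g_1=(1+c)b_1+b_2+k$ on a neighborhood of $W$;
\item[(ii)] $\Phi_{g_1}\ge\frac\eta2\,\delta^2|v|^4$ over $\overline B$, for $|\delta|\le1$.
\end{itemize}
\end{Prop}
\begin{proof}
Let $\beta:M\to[0,1]$ be smooth, equal to $0$ near $o$ and equal to $1$ near $M\setminus B_1$. Put $g_1=g_0+c\beta b_1$. By \eqref{eq_convex},
$$\Phi_{g_1}\ge\Phi_{g_0}+c\,\dot\Phi,\qquad\text{where }\dot\Phi=\partial_c\Phi_{g_0+c\beta b_1}\big|_{c=0}.$$
The function $\dot\Phi$ is $\iota$-invariant. It vanishes for $(\delta,u)=(0,0)$, since \eqref{eq_Rflat} is then quadratic in $c$. By \eqref{eq_even} and \eqref{eq_bump}, property (ii) holds for small $c>0$.
\end{proof}

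The number $c$ is now fixed. By Proposition \ref{prop_flat}, the function $\Phi_{g_1}|_{\delta=0}$ is non-negative on $W$ and vanishes exactly on $E_1\cup E_2$.

\section{The oscillating perturbation}
\subsection{The waves}
Given a function $\psi_j$ on $M$ and coordinates adapted to $z$, we write
$$d\psi_j(y)=2\re(\kappa_{j1}y_1+\kappa_{j2}y_2).$$
The numbers $|\kappa_{ja}|$ depend only on $z$. For each $z\in W$ some function has both of them non-zero at $z$.

By compactness we find functions $\psi_1,\dots,\psi_N$ on $M$ and real functions $\rho_1,\dots,\rho_N$ on $Z$ with the following properties. We have $\sum\rho_j^2>0$ on $W$. The bundles $E_1,E_2$ are defined and trivial near $K_j=\operatorname{supp}\rho_j$. Neither $\kappa_{j1}$ nor $\kappa_{j2}$ vanishes on $K_j$. Multiplying $\psi_1,\psi_2,\dots$ one after the other by small positive constants, we arrange that for $a=1,2$
\begin{equation}\label{eq_nonres}
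0<|\kappa_{ja}|\le\tfrac12\ \text{ on }K_j,\qquad |\kappa_{ja}|\ne|\kappa_{la}|\ \text{ on }K_j\cap K_l\ \text{ for }j\ne l .
\end{equation}
This fixes the map $\psi$. The profiles of the previous section do not involve it.

Choose smooth unit sections of $E_1$ and $E_2$ near $K_j$. They give adapted coordinates, and hence a coframe $\sigma_1,\sigma_2,\sigma_3$ of $T_zZ$, depending smoothly on $z$. We define the profile $h=\sum_jh_j$ by
\begin{equation}\label{eq_wave}
h_j=2\rho_j\re\left[e^{i\theta_j}\left(c\,\sigma_1\bar\sigma_2+\frac{1-c}{i\kappa_{j1}}\,\sigma_1\bar\sigma_3+\frac{1+c}{i\bar\kappa_{j2}}\,\sigma_3\bar\sigma_2\right)\right].
\end{equation}
It vanishes on each of the lines $E_1$ and $E_2$.

A change $y_a\mapsto e^{i\phi_a}y_a$ of adapted coordinates multiplies $\zeta$ by $e^{i(\phi_1+\phi_2)}$ and $\kappa_{ja}$ by $e^{-i\phi_a}$. So it multiplies all three terms in the inner bracket by $e^{i(\phi_1-\phi_2)}$. Consequently \eqref{eq_wave} holds in any adapted coordinates, provided $\rho_j$ is multiplied by a complex number of modulus one.

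\subsection{The second variation}
Let $z\in W$ and $a\in\{1,2\}$, and put $a'=3-a$. Let $v_0\in E_a$ be the unit vector of a system of adapted coordinates. We consider vectors $v=v_0+n$, where $n=(s,u)\in E_{a'}\oplus\cV$. In this subsection $\tau$ is a small real constant.

\begin{Prop}\label{prop_second}
Uniformly in $z\in W$ and $\theta\in T^N$ one has
$$\Phi_{g_1+\tau h}(z,\theta,\delta,v_0+n)=Q(n,\tau,\delta)+O\bigl((|n|+|\tau|+|\delta|)^3\bigr),$$
where $Q$ is a real quadratic form with $Q(n,0,0)=c^2|s|^2+\nu_a|u|^2$. Write
$$\min_nQ(n,\tau,\delta)=G_0\,\delta^2+G_1\,\tau\delta+G_2\,\tau^2 .$$
For each $a$ the coefficients are smooth functions on $W\times T^N$ with the following properties.
\begin{itemize}
\item[(i)] $G_0$ does not depend on $\theta$, and $G_0\ge\eta/2$ over $\overline B\setminus B_1$.
\item[(ii)] $G_1=\re\sum_jA_j(z)e^{i\theta_j}$, where $A_j$ vanishes outside $K_j$.
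\item[(iii)] $G_2=G(z)+\re\sum_{j\ne l}A_{jl}(z)e^{i(\theta_j-\theta_l)}$, where $A_{jl}$ vanishes outside $K_j\cap K_l$ and $G>0$ on $W$.
\end{itemize}
\end{Prop}
\begin{proof}
We expand at $(n,\tau,\delta)=0$. By \eqref{eq_Rflat} there is no constant term and no term linear in $n$, and $Q(n,0,0)$ is as stated. The term linear in $\delta$ vanishes by Lemma \ref{lem_limit} (iii). By \eqref{eq_convex} the coefficient of $\tau$ is $L_\gamma$ of the frozen form of $h$, where $\gamma$ is the straight line in the direction $v_0$. It is zero because $\gamma'$ stays in $E_a$. The minimum of $Q$ does not depend on the phase of $v_0$, by the homogeneity of $\Phi$.

Part (i) follows from Proposition \ref{prop_back} (ii), which gives $Q(n,0,\delta)\ge\frac\eta2\delta^2$. The part of $Q$ which is linear in $\tau$ is linear in the jet of $h$. So it has the form $\tau\re\sum_je^{i\theta_j}\ell_j(n,\delta)$, with linear forms $\ell_j$ which vanish outside $K_j$. As $Q(n,0,\delta)$ does not depend on $\theta$, this implies (ii).

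For (iii) we put $\delta=0$ and compute in the flat model with the germ \eqref{eq_germ}, where $x_a=1$ and $x_{a'}=s$. We need $L_\gamma h$ to first order in $(s,u,p_1,p_2,q)$. The frozen form of $h_j$ is given by \eqref{eq_wave} with $\theta_j$ replaced by $\theta_j+d\psi_j(y)$, and with three coefficients which are functions of $\zeta$ taking the stated values at $\zeta=0$. Each term contains $\sigma_{a'}(\gamma')$ or $\sigma_3(\gamma')$, and these are of first order. Hence all other factors may be evaluated on the straight line.

Let $a=1$, $\omega_j=\rho_je^{i\theta_j}$ and $\kappa_j=\kappa_{j1}$. On the line we have $\sigma_1(\gamma')=1$, and the phase factor is
$$e^{i(\kappa_jt+\bar\kappa_j\bar t)}=1+i\kappa_jt+i\bar\kappa_j\bar t-|\kappa_j|^2t\bar t+\dots$$
By \eqref{eq_sigma} we have, to first order,
$$\overline{\sigma_2(\gamma')}=\bar s+\bar p_2\bar t+\bar ut+\bar q\,t\bar t,\qquad\overline{\sigma_3(\gamma')}=\bar u+\bar q\,\bar t .$$
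The third term of \eqref{eq_wave} is of second order. We get
$$L_\gamma h_j=-2\re\Bigl(\omega_j\Bigl[c\bigl(-|\kappa_j|^2\bar s+i\kappa_j\bar p_2+i\bar\kappa_j\bar u+\bar q\bigr)+(1-c)\bigl(i\bar\kappa_j\bar u+\bar q\bigr)\Bigr]\Bigr).$$

For $a=2$ we conjugate the expression inside the real part in \eqref{eq_wave}, and put $\omega_j=\overline{\rho_je^{i\theta_j}}$ and $\kappa_j=-\kappa_{j2}$. The relevant terms are then $c\,\sigma_2\bar\sigma_1+\frac{1+c}{i\kappa_j}\sigma_2\bar\sigma_3$. To first order $\overline{\sigma_1(\gamma')}=\bar s+\bar p_1\bar t-\bar ut-\bar q\,t\bar t$, so that
$$L_\gamma h_j=-2\re\Bigl(\omega_j\Bigl[c\bigl(-|\kappa_j|^2\bar s+i\kappa_j\bar p_1-i\bar\kappa_j\bar u-\bar q\bigr)+(1+c)\bigl(i\bar\kappa_j\bar u+\bar q\bigr)\Bigr]\Bigr).$$

In both cases the square bracket equals $-c|\kappa_j|^2\bar s+ic\kappa_j\bar p_{a'}+i\bar\kappa_j\bar u+\bar q$. Put
$$P_0=\sum\omega_j,\qquad P_1=\sum\kappa_j\omega_j,\qquad P_2=\sum\bar\kappa_j\omega_j,\qquad P_3=\sum|\kappa_j|^2\omega_j .$$
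Together with \eqref{eq_Lflat} we obtain, up to terms of order three in $(s,u,p_1,p_2,q,\tau)$,
\begin{align*}
L_\gamma(g_1+\tau h)={}&-\lambda_1|p_1|^2-\lambda_2|p_2|^2-|q|^2+2c\re(\bar qs)+\nu_a|u|^2\\
&+2\tau\re\bigl(c\bar sP_3-ic\bar p_{a'}P_1-i\bar uP_2-\bar qP_0\bigr).
\end{align*}
The left-hand side is a strictly concave quadratic polynomial in $(p_1,p_2,q)$. Its maximum point depends smoothly on $(s,u,\tau)$ and vanishes with them. So the quadratic part of its maximum is the maximum of the right-hand side:
$$Q(n,\tau,0)=|cs-\tau P_0|^2+2c\tau\re(\bar sP_3)+\nu_a|u|^2-2\tau\re(i\bar uP_2)+\frac{c^2\tau^2}{\lambda_{a'}}|P_1|^2 .$$
The minimum over $n$ is attained at $cs=\tau(P_0-P_3)$ and $\nu_au=i\tau P_2$. This yields
$$G_2=2\re(\bar P_0P_3)-|P_3|^2-\frac{|P_2|^2}{\nu_a}+\frac{c^2}{\lambda_{a'}}|P_1|^2 ,$$
which has the form claimed in (iii). Since $\nu_a\ge1$ and $|\kappa_j|\le\frac12$, its mean value over $T^N$ is
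$$G=\sum_j|\rho_j|^2|\kappa_j|^2\Bigl(2-|\kappa_j|^2-\frac1{\nu_a}+\frac{c^2}{\lambda_{a'}}\Bigr)\ge\frac34\sum_j|\rho_j|^2|\kappa_j|^2>0 .$$
\end{proof}

\subsection{Removing the oscillating terms}
The second variation is positive only in the mean. We now cancel its oscillating part, and also the mixed term $G_1$. For $a=1,2$ consider the operator $\Delta_a$ on trigonometric polynomials in $\theta$, with coefficients depending on $z$, which is given by
$$\Delta_ae^{i\xi\cdot\theta}=\Bigl|\sum_j\xi_j\kappa_{ja}\Bigr|^2e^{i\xi\cdot\theta},\qquad\xi\in\bZ^N .$$
By \eqref{eq_nonres} the multiplier of $e^{\pm i\theta_j}$ has no zero on $K_j$, and that of $e^{i(\theta_j-\theta_l)}$ has no zero on $K_j\cap K_l$. By Proposition \ref{prop_second} (ii) and (iii) there are therefore smooth real functions $f_a,\tilde f_a$ on $W\times T^N$ with
$$\Delta_af_a=G-G_2,\qquad\Delta_a\tilde f_a=-G_1 ,$$
where the right-hand sides are those belonging to $E_a$. On $W$ we define
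\begin{equation}\label{eq_final}
g[\tau]=g_1+\tau h+\sum_{a=1}^2\bigl(\tau^2f_a+\tau\delta\tilde f_a\bigr)b_a .
\end{equation}
In $\Phi_{g[\tau]}$ the parameter $\delta$ of \eqref{eq_final} is always taken equal to the argument $\delta$. We write $r^2=|n|^2+\tau^2+\delta^2$.

\begin{Cor}\label{cor_corrected}
There are constants $\eta_1,C_1>0$ such that for constant $\tau$ and small $r$ the function $\Phi_{g[\tau]}(z,\theta,\delta,v_0+n)$ is bounded below by
\begin{itemize}
\item[(i)] $\eta_1r^2-C_1r^3$ over $\overline B\setminus B_1$;
\item[(ii)] $\eta_1r^2-C_1r^3-C_1\delta^2$ on all of $W$.
\end{itemize}
\end{Cor}
\begin{proof}
The new terms in \eqref{eq_final} are of second order in $(\tau,\delta)$. So they enter the quadratic Taylor polynomial only through the first variation in the flat model at $v_0$. Along the straight line in the direction $v_0\in E_a$ we have $b_a(\gamma')=1$ and $b_{a'}(\gamma')=0$, and the phases are $\theta_j+2\re(\kappa_{ja}t)$. By \eqref{eq_convex} the quadratic form $Q$ is thus replaced by
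$$Q+\tau^2\Delta_af_a+\tau\delta\Delta_a\tilde f_a=Q(n-n_*,0,0)+G\tau^2+G_0\delta^2 ,$$
where $n_*$ is the minimum point of $Q(\cdot,\tau,\delta)$, a linear function of $(\tau,\delta)$. This form is positive definite over $\overline B\setminus B_1$. On $W$ it becomes positive definite after adding a large multiple of $\delta^2$. The bounds are uniform because $W\times T^N$ is compact.
\end{proof}

\section{Metrics of positive holomorphic sectional curvature}
\subsection{Twistor spaces}
Let $\chi:M\to[0,1]$ be smooth, equal to $0$ near $\overline{B_1}$ and equal to $1$ outside $B$. In \eqref{eq_final} we now insert the function
$$\tau=\varepsilon\,\chi\circ\pi ,$$
and extend the result by $g_1$ over $B_1$. This gives a smooth profile $g$ on $Z$, which is positive definite for small $\varepsilon$ and $|\delta|\le1$.

\begin{theorem}\label{thm_main}
If $\varepsilon>0$ is sufficiently small, and $\delta>0$ is sufficiently small compared with $\varepsilon$, then the realization $g^{\delta,0}$ has positive holomorphic sectional curvature.
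\end{theorem}
\begin{proof}
We have to show that $\Phi_g>0$ for $v\ne0$. Over $B_1$ this is Proposition \ref{prop_back} (ii). Let $z\in W$.

We first account for the derivatives of $\tau$, working in finitely many local frames. By Lemma \ref{lem_limit} (i) and the Leibniz rule,
$$\Phi_g=\Psi(z,\theta,\delta,v,\tau,\tau',\tau''),\qquad\tau'=(\delta X_\mu\tau),\quad\tau''=(\delta^2X_\mu X_{\mu'}\tau).$$
Here $\Psi$ is smooth and does not depend on $\varepsilon$. For $\tau'=\tau''=0$ it is the function estimated in Corollary \ref{cor_corrected}. Moreover $\tau'=O(\varepsilon\delta)$ and $\tau''=O(\varepsilon\delta^2)$.

Consider the derivative of $\Psi$ with respect to a component of $\tau'$, at a point where $v=v_0\in E_a$ and $\delta,\tau,\tau',\tau''$ vanish. It is the first variation of $R(v_0)$ in the flat model, in the direction of the frozen form of $h$ multiplied by a linear function of $y$. This variation is zero by \eqref{eq_convex}, since $h$ vanishes on $E_a$. It follows that for $v=v_0+n$
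$$\bigl|\Phi_g-\Psi(z,\theta,\delta,v,\tau,0,0)\bigr|\le C\bigl(|\tau'|(r+|\tau'|)+|\tau''|\bigr)\le C_2\,\varepsilon r^2 ,$$
with constants independent of $\varepsilon$ and $\delta$.

Choose $r_0>0$ so small that Corollary \ref{cor_corrected} applies, and $C_1r+C_2\varepsilon\le\eta_1/2$, whenever $|n|,\varepsilon,\delta\le r_0$. For such values we obtain
$$\Phi_g\ge\tfrac12\eta_1\delta^2\quad\text{over }\overline B\setminus B_1,\qquad\qquad\Phi_g\ge\tfrac12\eta_1\varepsilon^2-C_1\delta^2\quad\text{over }M\setminus B,$$
where we used that $\tau=\varepsilon$ outside $B$. Both bounds are positive if $0<2C_1\delta^2<\eta_1\varepsilon^2$.

It remains to treat the unit vectors on $W$ which are not multiples of a vector $v_0+n$ with $|n|<r_0$. They form a compact set which does not depend on $\varepsilon$ or $\delta$ and does not meet $E_1\cup E_2$. On this set $\Psi$ is positive for $\delta=\tau=0$ and $\tau'=\tau''=0$, by \eqref{eq_Rflat}. By continuity it stays positive for small $\varepsilon$ and $\delta$.
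\end{proof}

\noindent
This proves {\bf Theorem A}.

\subsection{Topological consequences}
We use the theorem of Taubes \cite{Ta}: for every smooth closed oriented four-manifold $M_0$, the connected sum $M_0\#l\,\overline{\bC P}{}^2$ has an anti-self-dual metric for all sufficiently large $l$.

\begin{Cor}\label{cor_groups}
For every finitely presented group $\Gamma$ and every $n\ge3$ there is a compact Hermitian manifold of complex dimension $n$ with $H>0$ and fundamental group $\Gamma$.
\end{Cor}
\begin{proof}
Choose a closed oriented four-manifold $M_0$ with $\pi_1(M_0)=\Gamma$, and an anti-self-dual metric on $M=M_0\#l\,\overline{\bC P}{}^2$. Its twistor space $Z$ is an $S^2$-bundle over $M$, so $\pi_1(Z)=\Gamma$. By Theorem A it has a metric with $H>0$. For a product metric one has $R(v_1+v_2)=R(v_1)+R(v_2)$. Hence $Z\times\bC P^{n-3}$ has $H>0$ as well.
\end{proof}

\begin{Cor}\label{cor_further}
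\begin{itemize}
\item[(i)] Every positive integer is the holomorphic Euler characteristic $\chi(\mathcal O)$ of a simply connected compact Hermitian threefold with $H>0$.
\item[(ii)] The complement of a line in $\bC P^3$, and the domain $\{|z_0|^2+|z_1|^2>|z_2|^2+|z_3|^2\}\subset\bC P^3$, admit complete Hermitian metrics with $H\ge1$.
\end{itemize}
\end{Cor}
\begin{proof}
The Riemann--Roch theorem and the Chern numbers computed in \cite{H2} give $\chi(\mathcal O_Z)=1-b_1(M)+b_+(M)$. For (i) take $M_0$ to be $S^4$ or a connected sum of copies of $\bC P^2$. The manifolds in (ii) are the twistor spaces of Euclidean and of hyperbolic four-space. They cover the twistor spaces of a flat torus and of a closed oriented hyperbolic four-manifold. It suffices to lift the metrics of Theorem A and to rescale them.
\end{proof}

\noindent
Corollary \ref{cor_groups} is the first assertion of {\bf Theorem B}. The second follows from Proposition \ref{prop_small}, which excludes the group $\bZ^2$ in dimensions at most two.

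\begin{thebibliography}{BHPV}
\bibitem[AHZ]{AHZ} A.~Alvarez, G.~Heier, F.~Zheng, \emph{On projectivized vector bundles and positive holomorphic sectional curvature}, Proc. Amer. Math. Soc. 146 (2018), 2877--2882.
\bibitem[AHS]{AHS} M.~F.~Atiyah, N.~J.~Hitchin, I.~M.~Singer, \emph{Self-duality in four-dimensional Riemannian geometry}, Proc. Roy. Soc. London A 362 (1978), 425--461.
\bibitem[BHPV]{BHPV} W.~Barth, K.~Hulek, C.~Peters, A.~Van de Ven, \emph{Compact complex surfaces}, second edition, Springer, 2004.
\bibitem[BDS]{BDS} J.-P.~Bourguignon, A.~Deschamps, P.~Sentenac, \emph{Conjecture de H.~Hopf sur les produits de vari\'et\'es}, Ann. Sci. \'Ecole Norm. Sup. 5 (1972), 277--302.
\bibitem[CH]{CH} A.~Chaturvedi, G.~Heier, \emph{Hermitian metrics of positive holomorphic sectional curvature on fibrations}, Math. Z. 295 (2020), 349--364.
\bibitem[DGM]{DGM} J.~Davidov, G.~Grantcharov, O.~Mu\v{s}karov, \emph{Curvature properties of the Chern connection of twistor spaces}, Rocky Mountain J. Math. 39 (2009), 27--48.
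\bibitem[FP]{FP} J.~Fine, D.~Panov, \emph{The diversity of symplectic Calabi--Yau six-manifolds}, J. Topol. 6 (2013), 644--658.
\bibitem[HW]{HW} G.~Heier, B.~Wong, \emph{On projective K\"ahler manifolds of partially positive curvature and rational connectedness}, Doc. Math. 25 (2020), 219--238.
\bibitem[H1]{H1} N.~J.~Hitchin, \emph{On the curvature of rational surfaces}, Proc. Sympos. Pure Math. 27, Part 2 (1975), 65--80.
\bibitem[H2]{H2} N.~J.~Hitchin, \emph{K\"ahlerian twistor spaces}, Proc. London Math. Soc. 43 (1981), 133--150.
\bibitem[N]{N} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.
\bibitem[S]{S} L.~Sch\"afer, \emph{On the structure of nearly pseudo-K\"ahler manifolds}, arXiv preprint, December 2009.
\bibitem[Ta]{Ta} C.~H.~Taubes, \emph{The existence of anti-self-dual conformal structures}, J. Differential Geom. 36 (1992), 163--253.
\bibitem[Ts]{Ts} Y.~Tsukamoto, \emph{On K\"ahlerian manifolds with positive holomorphic sectional curvature}, Proc. Japan Acad. 33 (1957), 333--335.
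\bibitem[W]{W} H.~Wu, \emph{A remark on holomorphic sectional curvature}, Indiana Univ. Math. J. 22 (1973), 1103--1108.
\bibitem[Y1]{Y1} X.~Yang, \emph{Hermitian manifolds with semi-positive holomorphic sectional curvature}, Math. Res. Lett. 23 (2016), 939--952.
\bibitem[Y2]{Y2} X.~Yang, \emph{RC-positivity, rational connectedness and Yau's conjecture}, Camb. J. Math. 6 (2018), 183--212.
\bibitem[YZ]{YZ} X.~Yang, F.~Zheng, \emph{On real bisectional curvature for Hermitian manifolds}, Trans. Amer. Math. Soc. 371 (2019), 2703--2718.
\bibitem[Yau]{Yau} S.-T.~Yau, \emph{Problem section}, in: Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton, 1982, 669--706.
\end{thebibliography}

\end{document}
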